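# A smooth Lagrangian negative vertex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ Lagrangian 3-torus fibration with the topology of Gross's negative vertex. Its critical set is exactly a symplectic pair of pants, and its discriminant is exactly a Y-shaped graph. As a consequence, closed symplectic manifolds homeomorphic to the quintic threefold and to its mirror carry $C^\infty$ Lagrangian torus fibrations with trivalent discriminant. We also prove that no real-analytic map has the topology of the negative vertex.

## 1. Introduction

Gross's topological version of the Strominger–Yau–Zaslow conjecture [G] builds Calabi–Yau threefolds from torus fibrations that degenerate over a trivalent graph. The edges are threads of focus-focus fibres, and the vertices are *positive* or *negative*. The edges and the positive vertex have smooth Lagrangian models. Only the negative vertex contributes negative Euler characteristic, so the quintic cannot be built without it.

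We recall its definition, which is purely topological ([G], [CM1, §2]). Let $B$ be an open 3-ball containing a Y-shaped graph $\Delta=\{0\}\cup\Delta_1\cup\Delta_2\cup\Delta_3$. A proper continuous map $f:X\to B$ from a 6-manifold is a **negative fibration** if $X$ has a circle action, $f$ factors through a homeomorphism $X/S^1\cong T^2\times B$, and the following hold.

* The action is free off its fixed set $\Sigma$. Along $\Sigma$ it is locally linear with weights $(1,-1,0)$. The fibres over $B\setminus\Delta$ are 3-tori.
* $\Sigma$ is a pair of pants with $f(\Sigma)=\Delta$. The set $\Gamma=\Sigma\cap f^{-1}(0)$ is a figure eight whose loops $\Gamma_1,\Gamma_2$ form a basis of $H_1(T^2)$.
* Over $\Delta_1,\Delta_2,\Delta_3$, the surface $\Sigma$ consists of cylinders swept out by circles of classes $\Gamma_1$, $\Gamma_2$, $\Gamma_1+\Gamma_2$. In $\Sigma$, the loop $\Gamma_i$ has the $i$-th cylinder on one side and the third on the other.

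**Problem.** Is there a smooth Lagrangian negative fibration?

### Previous results

Joyce [J] pointed out that no local model was known for a smooth special Lagrangian fibration, "or even a smooth Lagrangian fibration", near the singular point of a negative fibre. The best results I know are these.

* Ruan [R] constructed Lagrangian fibrations on quintics by a gradient flow. The maps are not $C^\infty$.
* Castaño-Bernard and Matessi [CM1] made Gross's compactifications symplectic. Their negative model is only piecewise smooth over a 2-disc in the base, and its discriminant thickens to codimension one.
* Evans and Mauri [EM] obtained a Y-shaped discriminant for a *continuous* Lagrangian fibration on the local model. They explicitly leave aside smoothness across the discriminant.

Leung and Li [LL] remark that it seems the local model cannot be smooth. Zung asks for a clear description of the fibres at which the focus-focus threads of such fibrations meet [BMMT, §2].

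### New results

**Theorem A.** *There are a symplectic 6-manifold $X$ and a $C^\infty$ negative fibration $F:X\to B\subset\mathbb R^3$ with the following properties.*

1. *The components of $F$ Poisson commute, and the first generates the circle action.*
2. *The critical set of $F$ is exactly $\Sigma$, which is a smooth symplectic surface.*
3. *Every critical point over the three legs is nondegenerate, of focus-focus-regular type.*
4. *The central fibre is the union of $\Gamma$, on which $dF=0$, and one regular orbit $S^1\times\mathbb R^2$.*

Property 2 rules out the trivial device of gaining smoothness by making whole fibres critical.

**Theorem B.** *Let $(B,\Delta)$ be a compact simple integral affine 3-manifold with singularities whose negative vertices are straight, as in the main theorem of [CM1]. After sliding $\Delta$ in arbitrarily small neighbourhoods of the negative vertices, the associated Lagrangian torus bundle over $B\setminus\Delta$ extends to a $C^\infty$ Lagrangian fibration of a closed symplectic manifold over $B$. Its set of critical values is exactly $\Delta$. It is of focus-focus-regular type over the edges, positive at the positive vertices, and given by Theorem A at the negative vertices.*

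*In particular, such fibrations exist on closed symplectic manifolds homeomorphic to the quintic threefold and to its mirror.*

**Theorem C.** *No real-analytic map between real-analytic manifolds is a negative fibration.*

I do not claim that the fibres are special Lagrangian. Nor do I identify the symplectic form in Theorem B with a Kähler form; the corresponding question for the manifolds of [CM1] is recorded as open in [CM2].

### Method

Our use of a complex normal form was suggested by a similar picture in Efstathiou, Gutierrez-Guillen, Mardešić and Sugny [EGMS]. In a three-degree-of-freedom system with only a circle symmetry, they make focus-focus threads meet by forcing roots of a spectral polynomial to collide. The threads arrive tangentially, in cusps, and the meeting point is identified through a complex normal form.

Here we prescribe a collision of two roots in a conic bundle, so that three threads meet with *infinite* tangency (§§2–3). This concentrates all failure of smoothness at a single point. An explicit normal form, modelled on the complex $A_1$ singularity, shows that the total space is a smooth symplectic manifold there (§4). We then smooth the map without creating critical points (§5).

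No theorem of [EGMS] is used. Conic bundles are standard in this subject (see [AAK]), and formula (5) is of Gibbons–Hawking type. We also use Thurston's device of adding a large form from the base, Moser's method, and Symington's nodal slides [Sy].

We repeatedly use the following elementary fact. Suppose a function vanishes on a closed set, is smooth off that set, and tends to zero there together with all its derivatives. Then it is smooth. We call it *flat* along the set.

## 2. A collision of roots

Write $\zeta=\theta+ip=re^{i\vartheta}$ with $-\pi/2\le\vartheta\le3\pi/2$. Put $a(p)=e^{-1/p}$ for $p>0$ and $a(p)=0$ for $p\le0$. Choose a smooth function $k$ with $|k|\le1$, equal to $1$ for $\vartheta\le\pi/4$ and to $-1$ for $\vartheta\ge3\pi/4$. Define
$$\delta_0(\zeta)=e^{-2/r}k(\vartheta)+i\,a(p),\qquad\delta_0(0)=0 .$$
The two values on the negative imaginary axis are opposite. Thus $\pm\delta_0$ is a smooth two-valued function on $\mathbb C\setminus0$. Its argument increases by $\pi$ around the origin.

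**Lemma 1.** *For $0<r\le1$ and all $n$,*
$$e^{-2/r}\le|\delta_0|\le2e^{-1/r},\qquad|D^n\delta_0|\le C_nr^{-2n}|\delta_0|.\tag{1}$$

*Proof.* Where $|k|<1$ we have $p\ge r/\sqrt2$, so $a(p)\ge e^{-2/r}$. This gives the lower bound, and the upper bound is clear.

The $n$-th derivatives of the real part are $O(r^{-2n}e^{-2/r})$. Also $a^{(n)}(p)=O(p^{-2n}e^{-1/p})$. This is $O(r^{-2n}a(p))$ if $p\ge r/4$, and $O(e^{-1/(2p)})=O(e^{-2/r})$ if $0<p<r/4$. ∎

Consequently, a smooth function or form that is invariant under $\delta\mapsto-\delta$ remains smooth across $\zeta=0$ when we substitute $\delta=\delta_0(\zeta)$.

Choose a cutoff $\chi(\theta)\in[0,1]$ equal to $1$ for $\theta\le1/3$ and to $0$ for $\theta\ge2/3$. On the strip $0\le\theta\le1$, $|p|<1/4$, set
$$u_\pm(\zeta)=\frac\theta2\pm\Big[\chi\,\delta_0(\zeta)+(1-\chi)\big(\tfrac12+\delta_0(\zeta-1)\big)\Big]\in\mathbb C/\mathbb Z .$$
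The unordered pair $\{u_+,u_-\}$ descends to the annulus $\{\zeta\in\mathbb C/\mathbb Z:|p|<1/4\}$. It equals $\{\theta/2\pm\delta_0(\zeta)\}$ for $|\theta|<1/3$. Its key property is
$$\operatorname{Im}u_\pm=\pm a(p).\tag{2}$$
For $p\le0$ the bracket lies in $(0,\frac12)$, except at $\zeta=0,1$. Hence the roots coincide only at $\zeta=0$ in the annulus.

The graph of the pair is a double cover of the annulus with one branch point, so it is a pair of pants. Its slices in the torus with coordinates $(\theta,\operatorname{Re}u)$ are as follows.

* For $p>0$: two circles, of classes $(1,1)$ and $(1,0)$, at heights $\operatorname{Im}u=\pm a(p)$.
* For $p=0$: a figure eight with loops of these classes. Its complement in the torus is an open disc.
* For $p<0$: one circle of class $(2,1)$.

## 3. A fibration that is smooth except at one point

Choose an orientation-preserving diffeomorphism $S$ from $\mathbb C/\mathbb Z$ onto the complement of a point in $\mathbb C$, with $S(u)=u$ near $0$. To obtain it, modify $(1-e^{-2\pi iu})/2\pi i$ on a small disc. As $\operatorname{Re}u$ increases, the curve $S(\{\operatorname{Im}u=h\})$ runs clockwise around a disc $D_h$. These discs increase with $h$, and $0$ is interior to $D_h$ exactly when $h>0$.

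Put $s_\pm=S(u-u_\pm(\zeta))$ and consider the space
$$\{(\zeta,u,x,y):\ xy=s_+s_-\},\qquad u\in\mathbb C/\mathbb Z,\quad x,y\in\mathbb C,$$
with the circle action $(e^{i\varphi}x,e^{-i\varphi}y)$. Let $o=(0,0,0,0)$. Define
$$N=\big(|x|^2+|y|^2+|s_+|^2+|s_-|^2\big)^{1/2},\qquad t=\frac{|x|^2-|y|^2}{2N},\qquad h=\operatorname{Im}u,$$
with $t(o)=0$. The function $N$ vanishes only at $o$. Set
$$f=(t,p,h),$$
and let $X$ be the preimage of the open ball $B$ of radius $1/8$.

Off $o$, the defining equation is regular in the variables $(u,x,y)$. So $X\setminus o$ is a manifold and $\zeta$ is a submersion on it. For a constant $K\ge1$, put
$$\lambda_0=\frac{\operatorname{Im}(\bar x\,dx+\bar y\,dy+\bar s_+ds_++\bar s_-ds_-)}{2N},\qquad\lambda=-Kp\,d\theta+\lambda_0,\qquad\omega=d\lambda .\tag{3}$$
All these objects are symmetric in $s_\pm$, hence smooth off $o$. The form $\lambda$ is invariant and $\lambda(\partial_\varphi)=t$.

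Let $R_\pm=\sqrt{t^2+|s_\pm|^2}$. Then
$$|x|^2=(R_++t)(R_-+t),\qquad|y|^2=(R_+-t)(R_--t),\qquad N=R_++R_-.\tag{4}$$
Indeed, for fixed $s_\pm$, the first two expressions have product $|s_+s_-|^2$ and difference $2t(R_++R_-)$. This difference is an increasing bijection of $t\in\mathbb R$. So they parametrise all solutions $(|x|^2,|y|^2)$, and substitution gives the stated $N$ and $t$.

It follows that $(t,\zeta,u)$ identifies $X/S^1$ with $T^2\times B$, and that $f$ is proper. Where $x\ne0$, the functions $(t,\zeta,u,\arg x)$ are smooth coordinates, and similarly where $y\neq0$. Since $|y|^2+|s_\pm|^2=(R_\pm-t)N$, in these two charts we have
$$\lambda_0=t\,d\arg x+\sum_\pm\tfrac12(R_\pm-t)\,d\arg s_\pm=-t\,d\arg y+\sum_\pm\tfrac12(R_\pm+t)\,d\arg s_\pm .\tag{5}$$

The next lemma is proved in §4.

**Lemma 2.** *The form $\omega$ is nondegenerate on a punctured neighbourhood of $o$ that does not depend on $K\ge1$. For each $K$, some neighbourhood of $o$ is equivariantly homeomorphic to a neighbourhood of $0$ in standard $\mathbb C^3$, with weights $(1,-1,0)$, by a map that is a symplectomorphism off $o$.*

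We use this homeomorphism as the smooth chart at $o$.

**Proposition 3.** *For large $K$, $(X,\omega)$ is a smooth symplectic manifold with smooth moment map $t$, and $f$ is a negative fibration. On $X\setminus o$ the map $f$ is smooth with Poisson commuting components. Its critical set there is $\Sigma\setminus o$, and every critical point is nondegenerate of focus-focus-regular type.*

*Proof.* **Nondegeneracy.** We first show that $d\lambda_0$ is nondegenerate on the fibres of $\zeta$. Off the fixed set, (5) shows that its reduced form on the $u$-cylinder is
$$\sum_\pm\frac{s_\pm^*(\text{area form of }\mathbb C)}{2R_\pm}>0 .$$
At a fixed point other than $o$, the tangent space to the fibre is the $(x,y)$-space. There $d\lambda_0$ is $1/N$ times the standard form.

Now
$$\omega^3=3K\,d\theta\wedge dp\wedge(d\lambda_0)^2+(d\lambda_0)^3 .$$
For large $K$ this is nonzero on the compact set obtained from $f^{-1}(\overline B)$ by removing the first neighbourhood in Lemma 2. So $\omega$ is symplectic on $X$. The moment map $t$ is smooth at $o$ because the action is linear in the chart. The fixed set $\Sigma$ is a smooth symplectic surface.

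**Topology.** The set $\Sigma=\{x=y=0,\ u=u_\pm(\zeta)\}$ is the pair of pants of §2. By (2) it lies over the graph in the plane $t=0$ with legs
$$\Delta_1=\{p>0,\ h=a(p)\},\qquad\Delta_2=\{p>0,\ h=-a(p)\},\qquad\Delta_3=\{p<0,\ h=0\}.$$
Each fibre over $B\setminus\Delta$ is a circle bundle over $T^2$, trivialised by $\arg x$ or $\arg y$. Thus $f$ is a negative fibration.

**Lagrangian fibres.** The coordinates above show that $f$ is a submersion off $\Sigma$. By (2), each $s_\pm$ maps a fibre of $f$ into the curve $\partial D_{h\mp a(p)}$. Since $t$ and $p$ are constant on the fibre, (5) shows that $\lambda$ restricts to a closed form. So the components of $f$ Poisson commute.

**Critical points.** Take a point of $\Sigma\setminus o$ where, say, $s_+=0$ and $s_-=c\ne0$. In the local coordinates $(\zeta,x,y)$, up to terms of order three,
$$t=\frac{|x|^2-|y|^2}{2|c|},\qquad h-a(p)=\operatorname{Im}\frac{xy}{c}.$$
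These quadratic forms are the standard focus-focus pair on the $(x,y)$-space. By invariance, that space is the symplectic normal space of $\Sigma$. Finally, $dp\neq0$ on $T\Sigma$. ∎

## 4. The collision point: proof of Lemma 2

Near $o$ put $w=u-\theta/2$, so that $s_\pm=w\mp\delta_0(\zeta)$. Consider the cone
$$P=\{(x,y,w,\delta)\in\mathbb C^4\setminus0:\ xy=w^2-\delta^2\},\qquad N^2=|x|^2+|y|^2+2|w|^2+2|\delta|^2 .$$
On $P$, formula (3) with $s_\pm=w\mp\delta$ gives the Kähler form $d\lambda_0=i\partial\bar\partial N$. It is homogeneous of degree one under real dilations. The function $\delta$ is a holomorphic submersion on $P$. Hence, by homogeneity, there are $c,C>0$ with
$$|\{\operatorname{Re}\delta,\operatorname{Im}\delta\}_P|\ge cN,\qquad|\{N,\delta\}_P|\le CN.\tag{6}$$

### Deformation to a rotationally symmetric collision

Let $\delta_1=e^{-1/r}e^{i\vartheta/2}$. The quotient $\delta_1/\delta_0$ is single-valued and has winding number zero. It therefore has a smooth logarithm $L$ on the punctured disc. Put $\delta_\nu=e^{\nu L}\delta_0$ for $0\le\nu\le1$.

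By (1), $|\delta_\nu|\le2e^{-1/r}$, and each derivative of $\delta_\nu$ in $(\nu,\zeta)$ is $O(r^{-M}|\delta_\nu|)$ for some $M$. Define
$$X_\nu=\{(\zeta,x,y,w):xy=w^2-\delta_\nu(\zeta)^2\},$$
with the form given by (3). Then $X_0$ agrees with $X$ near $o$.

For $\zeta\ne0$, the space $X_\nu$ is locally the zero set of $G_1+iG_2=\delta-\delta_\nu(\zeta)$ in the symplectic manifold $(\mathbb C\times P,\ K\,d\theta\wedge dp+d\lambda_0)$. On it $N\ge|\delta_\nu|$, so
$$|\{G_1,G_2\}|\ge cN-|D\delta_\nu|^2\ge cN/2\tag{7}$$
for $r<r_0$, where $r_0$ is independent of $\nu$ and $K\ge1$. Hence $X_\nu$ is symplectic at these points.

At a point other than $o$ with $\zeta=0$, the function $\delta_\nu$ is flat. The form there is the direct sum of $K\,d\theta\wedge dp$ and the Kähler form of $\{\delta=0\}\subset P$. This proves the first assertion of the lemma.

The union of the manifolds $X_\nu\setminus o$, for $r<r_0$, is a smooth 7-manifold carrying the closed invariant 2-form (3). Its kernel is spanned by a smooth invariant vector field $\partial_\nu+Y$. Where defined, the flow of this field maps slices symplectically to slices.

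For $\zeta\ne0$, the vector $Y$ is symplectically orthogonal to $X_\nu$ in $\mathbb C\times P$. So it is a combination of the Hamiltonian vector fields of $G_1$ and $G_2$, determined by $dG_i(Y)=-\partial_\nu G_i$. By (7) the coefficients are $O(|\partial_\nu\delta_\nu|/N)$. With (6), this gives
$$|Y\zeta|+|YN|\le Cr^{-M}e^{-1/r}$$
for some $M$. In particular,
$$|Y(r^2+N)|\le C(r^2+N).$$
By continuity this holds at $\zeta=0$ as well.

The function $r^2+N$ has compact small sublevel sets and vanishes only at $o$. By Gronwall's inequality, trajectories starting near $o$ exist for $0\le\nu\le1$, in both directions, and $r^2+N$ changes along them by a bounded factor. We obtain an equivariant homeomorphism of germs $(X_0,o)\to(X_1,o)$ that is a symplectomorphism off $o$.

### An explicit chart for $X_1$

Define $v\in\mathbb C^3$ by $x=v_1+iv_2$, $y=-v_1+iv_2$, $w=v_3$. Then
$$X_1=\{(\zeta,v)\in\mathbb C\times\mathbb C^3:\ v\cdot v=e^{-2/r}e^{2i\psi}\},\qquad\psi=\vartheta/2 .$$
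For $\zeta\ne0$ write $v=e^{i\psi}(An+ib)$, where $n,b\in\mathbb R^3$, $|n|=1$, $n\cdot b=0$, and
$$j=|b|,\qquad A=\sqrt{j^2+e^{-2/r}}.$$
Then $N=2A$ and $\operatorname{Im}(\bar v\cdot dv)=|v|^2d\psi-2A\,b\cdot dn$. Hence $\lambda_0=A\,d\psi-b\cdot dn$. Since $d\theta\wedge dp=d(r^2d\psi)$,
$$\omega=d(H\,d\psi-b\cdot dn),\qquad H=A+Kr^2 .$$

Define
$$\Psi=e^{i\psi}\Big(A'n+\frac{ib}{A'}\Big)\in\mathbb C^3,\qquad A'=\Big(H+\sqrt{H^2-j^2}\Big)^{1/2}.$$
This is unchanged under $(\psi,n,b)\mapsto(\psi+\pi,-n,-b)$, and it is smooth for $\zeta\ne0$. We have $|\Psi|^2=2H$, so
$$\tfrac12\operatorname{Im}(\bar\Psi\cdot d\Psi)=H\,d\psi-b\cdot dn .$$
Thus $\Psi$ pulls the standard symplectic form back to $\omega$. For fixed $j$, $H$ increases from $j$ to $\infty$ with $r$. So $\Psi$ maps $\{\zeta\ne0\}$ bijectively onto $\{\Psi\cdot\Psi\ne0\}$.

Now consider a point with $\zeta=0$ and $v\ne0$. Nearby,
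$$A^2=\tfrac12(|v|^2+e^{-2/r}),\qquad j^2=\tfrac12(|v|^2-e^{-2/r}).$$
So $A$ and $j$ are smooth and positive, and $A-j$ is flat along $\zeta=0$. Hence $\sqrt{H-j}$ is $r$ times a smooth function. Using $A'=(\sqrt{H+j}+\sqrt{H-j})/\sqrt2$, we find
$$\Psi=\alpha_+v+\frac{\alpha_-}{r}\,\zeta\bar v,\qquad\alpha_\pm=\frac{\sqrt{H+j}\,(A^{-1}\pm j^{-1})+\sqrt{H-j}\,(A^{-1}\mp j^{-1})}{2\sqrt2}.$$
Since $A^{-1}-j^{-1}$ is flat, both $\alpha_+$ and $\alpha_-/r$ are smooth.

So $\Psi$ extends smoothly to $X_1\setminus o$. On $\zeta=0$ it is $v\mapsto v/\sqrt j$, a bijection of the punctured null cone. It preserves the 2-forms, so it is a local diffeomorphism for $r<r_0$. Finally, $|\Psi|^2=2H$ shows that it extends to a homeomorphism at $o$. It is equivariant for rotation of the first two coordinates, which has weights $(1,-1,0)$. ∎

## 5. Smoothing the map: proof of Theorem A

Composing $f$ with a sufficiently flat map of the base would give a smooth map, but the whole central fibre would become critical. To prevent this, we first push the nearby fibres towards the regular part of the central fibre at exactly the compensating rate.

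### Step 1. Coordinates

Let $D=T^2\setminus\Gamma$, an open disc, and write $f=(t,\xi)$ with $\xi\in\mathbb R^2$. Near $D\times\{0\}\subset T^2\times B$ we have $x\ne0$. The form $\beta=\lambda-t\,d\arg x$ descends to the quotient and is closed on the fibres of $f$.

Take a neighbourhood of $D\times\{0\}$ that meets these fibres in discs with a common centre. Integrating $\beta$ from that centre gives
$$\beta=d(\text{function})+\tilde q\cdot d\xi\pmod{dt}.$$
The reduced symplectic forms are $\sum d\tilde q_i\wedge d\xi_i$. So $\tilde q$ restricts to an immersion $q:D\to\mathbb R^2$ on the central fibre.

The local diffeomorphisms $(\tilde q,t,\xi)$ and $(q,t,\xi)$ agree on $D\times\{0\}$. We may therefore reparametrise a neighbourhood $\mathcal U$ of this set by coordinates $(z,t,\xi)$, $z\in D$, in which
$$f=(t,\xi),\qquad\omega_{\rm red}=\sum_i dq_i(z)\wedge d\xi_i .$$
All derivatives on $D$ below are taken in the flat coordinates $q$.

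### Step 2. A contracting flow on $D$

After translating $q$, identify a small disc in $D$ with $\{|q|<3R\}$. Let $\mathbb D=\{|q|<R\}$. Choose:

* a vector field $V$ on $D$, equal to $-q$ on $\{|q|\le2R\}$, all of whose forward trajectories converge to the centre of $\mathbb D$;
* a locally finite partition of unity $(\chi_j)_{j\ge0}$ with compact supports, with $\chi_0=1$ on $\mathbb D$ and $\operatorname{supp}\chi_0\subset\{|q|<2R\}$;
* a smooth nondecreasing function $\eta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$;
* a smooth nondecreasing function $m$ with $m(s)=s$ for $s\le\frac12$ and $m(s)=1$ for $s\ge2$.

Choose $3<\sigma_0<\sigma_1<\cdots\to\infty$ so that
$$E_j=\operatorname{supp}\chi_j\times\{|(t,\xi)|\le e^{-\sigma_j}\}\subset\mathcal U,$$
and so that the slices $z=\text{const}$ of $E_j$ have diameter less than $1/(j+1)$ in $T^2\times B$. Then $E=\bigcup E_j$ is disjoint from $\Sigma$ and is closed in $(T^2\times B)\setminus\Gamma$.

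Let $M(\sigma)\ge\max(e^\sigma,2/R)$ be a nondecreasing function that bounds the derivatives, of orders at most $\sigma$, of the following:

* the fields $\chi_jV$ with $\sigma_j\le\sigma$;
* the functions $(q,t,\xi)$ on the compact subsets of $X$ lying over those $E_j$;
* the map $f$ on $\{e^{-\sigma}\le|f|\le e^{-\sigma_0}\}$.

For a smooth function $\kappa\ge M$, to be fixed shortly, set
$$W_\sigma=-c_0\,\eta(\sigma-\sigma_0)\,\chi_0\,m\big(\kappa(\sigma)|q|\big)\frac q{|q|}+\sum_{j\ge1}c_j\,\eta(\sigma-\sigma_j)\,\chi_jV .$$
Outside $\mathbb D$ this does not depend on $\kappa$. Fix $c_j>0$ so small that $\|DW_\sigma\|\le\frac12$ there. Inside $\mathbb D$ only the first term is present, and $DW_\sigma$ is symmetric and negative semidefinite. Thus
$$\langle DW_\sigma\,e,e\rangle\le\tfrac12|e|^2\ \text{ on }D,\qquad\|DW_\sigma\|\le C/|q|\ \text{ on }\mathbb D.\tag{8}$$

Now put $1/\kappa(\sigma)=\sum_{n\ge0}\epsilon_n(1-\eta(\sigma-n))$, where $\epsilon_n>0$ are small and decrease fast enough. Then, for $\sigma\ge\sigma_0$,
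$$\kappa\ge M,\qquad0\le\kappa'\le c_0\kappa^2,\qquad\kappa'=o(\kappa^2),\qquad|\kappa^{(n)}|\le C_n\kappa^{n+1}.$$
Define
$$\rho(\sigma)=\exp\Big(-c_0\int_{\sigma_0}^\sigma\eta(s-\sigma_0)\kappa(s)\,ds\Big).$$
Since $(\log\kappa)'=o(\kappa)$,
$$\rho(\sigma)\kappa(\sigma)^n\to0\quad\text{as }\sigma\to\infty,\text{ for every }n.\tag{9}$$

Let $Q_\sigma$ be the flow of $W_\sigma$, with $Q_\sigma=\mathrm{id}$ for $\sigma\le\sigma_0$. Each $Q_\sigma$ is a compactly supported diffeomorphism of $D$.

The field $W_\sigma$ is a nonnegative multiple of $V$. On a compact set outside $\mathbb D$ it is eventually a fixed positive multiple. So every trajectory enters $\mathbb D$ and stays there. After time $\sigma_0+1$, a trajectory in $\mathbb D$ moves inward with speed at least $c_0/4$ as long as $\kappa|q|\ge\frac14$. Hence there is a first time $\tau(z)\ge\sigma_0+1$ at which $Q_\sigma z$ lies in $\mathbb D$ and satisfies $\kappa|q|\le\frac14$.

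For $\sigma\ge\sigma_0+1$, the region $\kappa|q|<\frac12$ is forward invariant, because $\kappa'\le c_0\kappa^2$. In it $W_\sigma=-c_0\kappa q$. Therefore
$$\rho(\sigma)^{-1}DQ_\sigma(z')\ \text{ is independent of }\sigma\ge\tau(z),\text{ for all }z'\text{ near }z.\tag{10}$$

### Step 3. The new fibration

Put $G_\sigma(z,\xi)=DQ_\sigma(z)^{-\mathsf T}\xi$. Then $\partial_\sigma G_\sigma=-(DW_\sigma)^{\mathsf T}G_\sigma$. By (8), the function $\mathcal E=e^{2\sigma}(t^2+|G_\sigma|^2)$ satisfies
$$\partial_\sigma\mathcal E\ge\mathcal E.\tag{11}$$
For $(t,\xi)\ne0$, the equation $\mathcal E=1$ therefore has a unique solution $\sigma=T(z,t,\xi)$, and $T$ is smooth. Moreover $T\to\infty$ exactly when $(t,\xi)\to0$, locally uniformly in $z$. We set $T=\infty$ at $(t,\xi)=0$.

Define
$$\Phi(z,t,\xi)=\big(z,t,G_T(z,\xi)\big),\qquad\Phi(z,0,0)=(z,0,0).$$
Its inverse is
$$(z,t,b)\mapsto\big(z,t,DQ_\sigma(z)^{\mathsf T}b\big),\qquad\sigma=-\log|(t,b)|.\tag{12}$$

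Let $\sigma_z=\min\{\sigma_j:z\in\operatorname{supp}\chi_j\}$. For $\sigma\le\sigma_z$, the map $Q_\sigma$ is the identity near $z$. So $\Phi$ is the identity outside $E$ and preserves each slice of $E$.

By the condition on diameters, $\Phi$ extends by the identity to a homeomorphism of $T^2\times B$. Lift it to $X$ by keeping $\arg x$ fixed over $\mathcal U$. The lift is an equivariant homeomorphism. It is a diffeomorphism off the central fibre and the identity near $\Sigma\setminus\Gamma$.

Define also
$$\phi(t,b)=\big(t,\ \rho(-\log|(t,b)|)\,b\big),\qquad\phi(0)=0 .$$
Since $\rho$ is positive and nonincreasing, $\phi$ is a homeomorphism of $B$ and a diffeomorphism off $0$. Set
$$F=\phi\circ f\circ\Phi=(t,F').$$
On $\mathcal U$, off the central fibre, we have $F'=\rho(T)G_T$.

The map $F$ is topologically conjugate to $f$, so it is a negative fibration. Off the central fibre it is smooth, with the same critical points as $f$, of the same type.

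By (12), a reduced fibre of $F$ is, within $\mathcal U$, the graph of the exact form $d(b\cdot q\circ Q_\sigma)$, where $b$ and $\sigma$ are constant. It is therefore Lagrangian. It differs from the old fibre $\xi=b$ by the differential of a compactly supported function, so its action integrals are unchanged. Thus $\phi$ identifies the affine structures induced by $f$ and $F$.

### Step 4. The regular part of the central fibre

Near a point where $T>\tau(z)$, statement (10) gives
$$F'(z',t,\xi)=\rho(\tau)\,DQ_\tau(z')^{-\mathsf T}\xi,\qquad\text{with }\tau=\tau(z)\text{ held fixed}.\tag{13}$$
This applies at every point over $D\times\{0\}$. So $F$ is a smooth submersion along $f^{-1}(0)\setminus\Gamma\cong S^1\times\mathbb R^2$.

### Step 5. Flatness along $\Gamma$

We show that each derivative of $F'$ tends to zero as a point of $X\setminus\Gamma$ approaches $\Gamma$. Constants may depend on the order of the derivative.

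Outside $E$ we have locally $F=\phi\circ f$. Put $\sigma=-\log|f|$. By the choice of $M$ and $\kappa$, each derivative of $F'$ is $O(\rho(\sigma)\kappa(\sigma)^C)$. This tends to zero by (9).

For a point over $E$, put $\sigma_*=\min(T,\tau(z))$. Then $\sigma_*\ge\sigma_z$. So the point lies over some $E_j$ with $\sigma_j\le\sigma_*$, and $\sigma_*\to\infty$ as the point approaches $\Gamma$. Call a quantity *tame* if it is $O(\kappa(\sigma_*)^C)$ for some $C$.

All derivatives of $W_\sigma$ in space and time are tame for $\sigma\le\sigma_*$. Along the trajectory of $z$ we claim that
$$\int_{\sigma_0}^{\sigma_*}\|DW_\sigma(Q_\sigma z)\|\,d\sigma\le C+\tfrac12\sigma_*+C\log\big(4R\kappa(\sigma_*)\big).\tag{14}$$
The first term accounts for the interval $[\sigma_0,\sigma_0+1]$, and the second for the time spent outside $\mathbb D$. During the remaining time, $|q|\ge1/(4\kappa(\sigma_*))$ and the inward speed is at least $c_0/4$. So (8) bounds this part by $C\int d|q|/|q|$, which gives the third term.

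Since $e^{\sigma_*}\le\kappa(\sigma_*)$, (14) shows that the transition matrices of the linearised flow, and their inverses, are tame up to time $\sigma_*$. Each higher derivative of $Q_\sigma$ at $z$ solves the same linear equation, with an inhomogeneous term that is polynomial in lower derivatives of $Q_\sigma$ and in derivatives of $W_\sigma$. By induction and variation of constants, all of them are tame. Time derivatives are then tame by the flow equation. Hence all derivatives of $G_\sigma(z,\xi)$ at $\sigma=\sigma_*$ are tame.

If $T>\tau(z)$, formula (13) shows that each derivative of $F'$ is $\rho(\sigma_*)$ times a tame quantity.

If $T\le\tau(z)$, differentiate the equation $\mathcal E=1$ implicitly. By (11), $\partial_\sigma\mathcal E\ge1$ there, so all derivatives of $T$ are tame. Again each derivative of $F'=\rho(T)G_T$ is $\rho(\sigma_*)$ times a tame quantity.

Passing from $(q,t,\xi)$ to smooth coordinates on $X$ costs another tame factor, by the choice of $M$. By (9), all derivatives of $F'$ tend to zero at $\Gamma$.

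Thus $F$ is $C^\infty$, and its components Poisson commute by continuity. On $\Gamma$ we have $dF'=0$, and $dt=0$ because $\Gamma$ is fixed by the action. So the critical set is exactly $\Sigma$. This proves Theorem A. ∎

## 6. Closed manifolds: proof of Theorem B

### The affine negative vertex

Use coordinates $(t,\ell_1,\ell_2)$ on $\mathbb R^3$. Put $\ell_3=-\ell_1-\ell_2$ and $t_+=\max(t,0)$. Let $\Delta_i$ be a curve issuing from $0$ that lies in the sector $\{t=0,\ \ell_i>\ell_j\text{ for }j\ne i\}$ and is a smooth graph over $\ell_i>0$.

Declare $(t,\ell_1,\ell_2)$ to be integral affine on both open half-spaces. Across the three regions of the plane $t=0$, use the charts
$$\begin{array}{ll}(t,\ \ell_1,\ \ell_2)&\text{between }\Delta_2\text{ and }\Delta_3,\\(t,\ \ell_1+t_+,\ \ell_2)&\text{between }\Delta_1\text{ and }\Delta_2,\\(t,\ \ell_1+t_+,\ \ell_2-t_+)&\text{between }\Delta_1\text{ and }\Delta_3.\end{array}\tag{15}$$
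A *straight* negative vertex is one whose legs are rays. In the polyhedral description of [CM2, §2], the legs join the barycentre of the triangle with vertices $(0,0),(1,0),(1,-1)$ to the midpoints of its sides.

A *slide* moves the legs within the plane $t=0$ and keeps the formulas (15). It changes neither the topology of the pair $(B,\Delta)$ nor the monodromy.

**Lemma 4.** *Near the vertex, the affine structure induced by $F$ has the form (15).*

*Proof.* By Step 3 it suffices to treat $f$. Define
$$J(t,h)=\frac1{2\pi}\int_{D_h}\frac{d\operatorname{Re}s\wedge d\operatorname{Im}s}{2\sqrt{t^2+|s|^2}} .$$
This function is continuous and strictly increasing in $h$. Put $K'=K/2\pi$, and write $a=a(p)$.

Lift cycles from $T^2$ with $\arg x$ constant if $t>0$, and with $\arg y$ constant if $t<0$. By (5), the action $\frac1{2\pi}\oint\lambda$ of the $\operatorname{Re}u$-cycle is
$$-J(t,h-a)-J(t,h+a).$$
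Along the $\theta$-cycle, for $p>0$, $s_+$ winds once anticlockwise around $\partial D_{h-a}$, while $s_-$ has degree zero on its curve. For $p<0$ the two paths together wind once. So the action of this cycle is
$$-K'p+J(t,h-a).$$
Hence on both half-spaces $t$ and the functions
$$\ell_1=K'p+J(t,h+a)-J(0,0),\qquad\ell_2=K'p-J(t,h-a)+J(0,0)$$
are action coordinates.

Near a regular value with $t=0$, the first formula in (5) is valid on both sides. It replaces $J(t,h)$ by $J(t,h)+t_+-t$ when $h>0$, and leaves it unchanged when $h<0$. Up to integral linear changes, this gives the three charts (15).

The map $(t,p,h)\mapsto(t,\ell_1,\ell_2)$ is injective. Suppose two points have the same image and $p'>p$. Monotonicity of $J$ gives $h'+a(p')<h+a(p)$ and $h'-a(p')>h-a(p)$. Then $a(p')<a(p)$, which is impossible. So $p'=p$, and then $h'=h$. By invariance of domain, the map is a homeomorphism onto an open set.

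On $\Delta_1$ we have $\ell_1>\ell_2=K'p>0$. On $\Delta_2$ we have $\ell_2>\ell_1=K'p>0$. On $\Delta_3$ we have $\ell_1=\ell_2=K'p<0$. In each case the leg is smooth, and $\ell_i$ has nonzero derivative along $\Delta_i$. ∎

### Gluing

Let $\Lambda\subset T^*(B\setminus\Delta)$ be the lattice of differentials of integral affine functions. We use two results of Castaño-Bernard and Matessi [CM1, Propositions 4.17 and 4.18] about the bundle $T^*(B\setminus\Delta)/\Lambda$ over a simple affine manifold.

1. Over a neighbourhood of a positive vertex, the bundle extends to a smooth Lagrangian fibration of positive type.
2. Suppose the bundle has been extended near the two ends of an edge by *generic-singular* fibrations. These are smooth Lagrangian fibrations with nondegenerate singularities and the topology of a nodal elliptic fibration times $S^1\times(0,1)\to(0,1)$. Then the extension continues, as a generic-singular fibration, over the whole edge. The edge may be curved within its invariant plane.

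At each negative vertex, slide the legs so that near the vertex they agree with those of Lemma 4. This is possible because both versions of $\Delta_i$ are graphs over $\ell_i$ in the same convex sector, so we can interpolate between them with a cutoff. A neighbourhood of the vertex is now affinely isomorphic to a neighbourhood of $0$ in the base of $F$.

Since $F$ has regular points on its central fibre, it has a Lagrangian section near $0$. Action-angle coordinates based on this section identify the regular fibres of $F$ symplectically with the bundle $T^*(B\setminus\Delta)/\Lambda$. Glue in $F$ by this identification.

Insert the positive vertices by (1). Along its legs $F$ is generic-singular, so the edges can be filled in by (2). The local models provide smooth charts on $B$ along $\Delta$, compatible with the given smooth structure off $\Delta$. The resulting map is $C^\infty$ and proper, so its total space is closed.

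Topologically, we have compactified a torus bundle with a section by Gross's three local models. Apply this to the affine 3-sphere associated with the quintic in [CM1], and to its Legendre dual. As in [CM1], Gross's theorem [G, Theorem 0.2 and §4] identifies the total spaces with the quintic and its mirror up to homeomorphism. ∎

## 7. No analytic model: proof of Theorem C

We use Sullivan's theorem [Su]: the link of any point of a real-analytic set $W$ has even Euler characteristic. Equivalently, the local Euler characteristic
$$\chi_w(W)=\sum_n(-1)^n\dim H^n(W,W\setminus w;\mathbb Q)$$
is odd at every $w\in W$.

Suppose that $F:X\to B$ is a real-analytic negative fibration. A proper analytic map has a subanalytic stratification and is locally trivial over the strata of the base, by [H] and Thom's isotopy lemma. Now $\Delta$ is precisely the set of points whose fibre is not a 3-torus. So $\Delta$ is subanalytic. Being one-dimensional, it is semianalytic [BM].

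Near $0$, the leg $\Delta_3$ therefore has a primitive Puiseux parametrisation $\gamma(s)$, $s>0$. Let $Z=\gamma((-\epsilon,\epsilon))$. The complexification of $\gamma$ is injective on a small disc, so $Z$ is the set of real points of a complex curve germ. Thus $Z$ is a real-analytic set homeomorphic to an interval.

After shrinking, the other half of $Z$ either coincides with a leg or misses $\Delta$. So $Z$ misses $\Delta_i$ for some $i\in\{1,2\}$.

Let $W=F^{-1}(Z)$, a real-analytic set. Choose $w\in\Gamma_i$ different from the double point of $\Gamma$. Near $w$, the set $\Sigma_W=\Sigma\cap W$ consists of $\Gamma_i$ and the cylinder over $\Delta_3$. It is a closed half-plane with $w$ on its boundary, so
$$\chi_w(\Sigma_W)=0 .$$

Let $\pi:W\to T^2\times Z$ be the quotient by the circle action, and let $\iota$ be the inclusion of the complement of $\Sigma_W$ in $T^2\times Z$. The map $\pi$ is proper. It is an oriented circle bundle off $\Sigma_W$ and is bijective over $\Sigma_W$. Hence
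$$\pi_*\mathbb Q=\mathbb Q,\qquad R^1\pi_*\mathbb Q=\iota_!\mathbb Q,$$
and the higher direct images vanish.

Apply the Leray spectral sequence with supports in $w$, and then the exact sequence $0\to\iota_!\mathbb Q\to\mathbb Q\to\mathbb Q_{\Sigma_W}\to0$. This gives
$$\chi_w(W)=\chi_w(T^2\times Z)-\big(\chi_w(T^2\times Z)-\chi_w(\Sigma_W)\big)=0,$$
which contradicts Sullivan's theorem. ∎

## References

[AAK] M. Abouzaid, D. Auroux, L. Katzarkov, *Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces*, Publ. Math. IHÉS 123 (2016).

[BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).

[BMMT] A. Bolsinov, V. Matveev, E. Miranda, S. Tabachnikov, *Open problems, questions, and challenges in finite-dimensional integrable systems*, arXiv:1804.03737.

[CM1] R. Castaño-Bernard, D. Matessi, *Lagrangian 3-torus fibrations*, J. Differential Geom. 81 (2009), 483–573; arXiv:math/0611139.

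[CM2] R. Castaño-Bernard, D. Matessi, *Conifold transitions via affine geometry and mirror symmetry*, arXiv:1301.2930.

[EGMS] K. Efstathiou, G. J. Gutierrez-Guillen, P. Mardešić, D. Sugny, *Hamiltonian monodromy in a Tavis-Cummings system with an $A_2$ singularity*, arXiv:2604.14835.

[EM] J. D. Evans, M. Mauri, *Constructing local models for Lagrangian torus fibrations*, Ann. H. Lebesgue 4 (2021), 537–570.

[G] M. Gross, *Topological mirror symmetry*, Invent. Math. 144 (2001); arXiv:math/9909015.

[H] R. Hardt, *Stratification of real analytic mappings and images*, Invent. Math. 28 (1975).

[J] D. Joyce, *Singularities of special Lagrangian fibrations and the SYZ conjecture*, arXiv:math/0011179.

[LL] N. C. Leung, Y. Li, *Twin Lagrangian fibrations in mirror symmetry*, arXiv:1506.04625.

[R] W.-D. Ruan, *Lagrangian torus fibration of quintic Calabi-Yau hypersurfaces* I–III, arXiv:math/9904012, math/0411264, math/9909126.

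[Su] D. Sullivan, *Combinatorial invariants of analytic spaces*, Proceedings of Liverpool Singularities Symposium I, Lecture Notes in Math. 192 (1971).

[Sy] M. Symington, *Four dimensions from two in symplectic topology*, Proc. Sympos. Pure Math. 71 (2003).
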